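\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{facts}[thm]{Facts}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\DeclareMathOperator{\eh}{eh}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ranexp}{\RR_{\mathrm{an},\exp}}
\newcommand{\Hpoly}{\HH_{\mathrm{poly}}}
\newcommand{\Rpoly}{\mathcal{R}_{\mathrm{poly}}}
\newcommand{\Mpoly}{\mathfrak{M}_{\mathrm{poly}}}
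\numberwithin{equation}{section}

\title[Series with $\log$-$\exp$-analytic coefficients]{Differential transcendence of series with $\log$-$\exp$-analytic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a divergent power series whose coefficients are the values of a function definable in $\Ranexp$ satisfies no algebraic differential equation, not even one with convergent power series as coefficients. In particular, $\sum n^nz^n$ and the ordinary generating series of labelled trees are differentially transcendental, which answers a question of Rubel. The obstruction comes from continuing definable germs on the Riemann surface of the logarithm. We also use it to treat a large class of series with finite radius of convergence, and to determine all definable sequences that satisfy a linear recurrence with polynomial coefficients.
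\end{abstract}

\maketitle

\section*{Introduction}

The o-minimal structure $\Ranexp$ of \cite{DM,DMM94} provides a generous notion of ``closed form'' for a real sequence. Every function built from $x$ and real constants by field operations, $\exp$, $\log$ and restricted analytic functions is definable in it. We write $\HH$ for the Hardy field of germs at $+\infty$ of definable functions, the \textbf{$\log$-$\exp$-analytic germs}. Each $f\in\HH$ has a generating series $$G_f(z):=\sum_{n\ge n_0}f(n)z^n,$$ determined up to a polynomial. A basic question about such a series is whether it satisfies a nontrivial linear, or at least algebraic, differential equation over $\CC(z)$. It is then called \textbf{D-finite}, respectively \textbf{differentially algebraic}.

For many particular $f$, such as $\sqrt x$, $\log x$, $e^{\sqrt x}$ and $x^x$, the series $G_f$ is known not to be D-finite: see Gerhold \cite{Ge}, Flajolet, Gerhold and Salvy \cite{FGS05,FGS10}, and Bell, Gerhold, Klazar and Luca \cite{BGKL}. Nonlinear equations are harder to exclude. Maillet's theorem \cite{Mai,Mal} does so when the coefficients outgrow every power of $n!$. Klazar \cite{Kl} and Bostan, Di Vizio and Raschel \cite{BDR} do so for the Bell numbers and their relatives, by means of a functional equation for the generating series. These results leave open Rubel's question \cite{Ru} whether $$\sum_{n\ge1}n^nz^n$$ is differentially algebraic, and we know of no answer in the literature. By Cayley's formula, this is the same as asking about the ordinary generating series $\sum n^{n-2}z^n$ of labelled trees.

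We show that the answer is negative and that, in fact, \emph{no} divergent $G_f$ is differentially algebraic (Transcendence Theorem \ref{main}).

\begin{rmk}
The shape of the asymptotic expansion of $n^n$ cannot be the reason: $n!\,e^n$ has an expansion of the same shape, and its generating series is D-finite. What separates the two sequences is that Stirling's series diverges.
\end{rmk}

The idea for exploiting this difference comes from Kaiser and Speissegger \cite{KS}. They attach to each $h\in\HH$ an \textit{exponential height} $\eh(h)$, and they prove that it governs how far $h$ continues on the Riemann surface $\LL$ of the logarithm. In particular, a germ of height at most $0$ continues, with control of its modulus, to sectors of arbitrarily large opening. We can therefore integrate along paths that wind around the origin more than once. A differential equation imposes relations on these integrals, and the relations force the integrand to be single-valued, which $x^x$ is not. The same conflict gives two further results, Theorems \ref{radius} and \ref{recurrence}.

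Several other ideas are borrowed. Coefficients of rapidly divergent series were linearized by Bender \cite{Be}; see also Borinsky \cite{Bo}. That the difference of two sums of a formal solution is controlled by the linearized equation underlies \'Ecalle's bridge equation \cite{Ec}. This principle was recently used in \cite{Pat} to prove differential transcendence, by exhibiting infinitely many exponential rates. The series $\sum n^nz^n$ shows only one rate, so we linearize twice and use a different obstruction. Integral representations of $G_f$ were applied to D-finiteness in \cite{FGS10}, and meromorphic continuation by means of a recurrence is used in \cite{BGKL}.

Section \ref{statements} contains the statements, and Section \ref{hardy} recalls what we need from \cite{KS}. The Transcendence Theorem is proved in Sections \ref{linearization}--\ref{saddle}, and the other two theorems in Sections \ref{radius_section} and \ref{recurrence_section}.

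\section{The results and an outline of the method}\label{statements}

We write $\CC\{z\}$ for the ring of convergent power series and $\CC(\{z\})$ for its fraction field.

\begin{thm}[Transcendence]\label{main}
Let $f\in\HH$ be positive with $\log f(x)/x\to+\infty$. Let $a_n$ be complex numbers such that $$a_n=f(n)\big(1+O(n^{-N})\big)\quad\text{for every }N\in\NN.$$ Then $\sum a_nz^n$ is not differentially algebraic over $\CC(\{z\})$.
\end{thm}

\begin{cor}
None of the series $\sum n^nz^n$, $\sum n^{n-2}z^n$, $\sum\lfloor n^{n/2}\rfloor z^n$ and $\sum\lfloor(\log n)^n\rfloor z^n$ is differentially algebraic over $\CC(\{z\})$. \qed
\end{cor}

Read in the other direction, the theorem says that the coefficients of a divergent, differentially algebraic series are never interpolated by a definable function. The case $\sum n!\,z^n$ gives the undefinability of the Gamma function, due to van den Dries, Macintyre and Marker \cite{DMM97}. The divergence of Stirling's series generalizes in the same way:

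\begin{cor}
Let $\sum a_nz^n$ be differentially algebraic over $\CC(\{z\})$, and assume that there is an asymptotic expansion $$a_n\sim n^{\alpha n}\lambda^nn^\beta\sum_{k\ge0}c_kn^{-k}$$ with $\alpha,\lambda,c_0>0$ and $\beta,c_k\in\RR$. Then $\sum c_kT^k$ has radius of convergence $0$. \qed
\end{cor}

For series with a finite, positive radius of convergence, we need a hypothesis on the height. It holds, for instance, for $x^\beta$, $\log x$, $e^{\pm\sqrt x}$, $x^{\log x}$, $e^{x/\log x}$ and $e^{1/x}$.

\begin{thm}[Finite Radius]\label{radius}
Let $f\in\HH$ be positive with $\log f=O(x)$ and $\eh(\log f)\le0$. Then $G_f$ is differentially algebraic over $\CC(z)$ if and only if $f=\lambda^xr(x)$ for some $\lambda>0$ and $r\in\RR(x)$.
\end{thm}

For linear equations, no hypothesis is needed.

\begin{thm}[Recurrence]\label{recurrence}
Let $f\in\HH$. Then $G_f$ is D-finite if and only if $f$ is a finite sum of germs $\lambda^xr(x)$ with $\lambda>0$ and $r\in\RR(x)$.
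\end{thm}

We do not classify the remaining convergent, differentially algebraic $G_f$. The next example shows that they need not be D-finite.

\begin{expl}
Let $0<\rho<1$. The theta function $\sum_{n\in\ZZ}\rho^{n^2}u^n$ is a differentially algebraic entire function of $z=u+1/u$. For $n\ge1$, its $n$th Taylor coefficient is $$\rho^{n^2}\sum_{k\ge0}(-1)^k\frac{n+2k}{n+k}\binom{n+k}k\rho^{4k^2+4kn}.$$ The sum is a convergent power series in $1/n$ and $n\rho^{4n}$, so this sequence is $\log$-$\exp$-analytic.
\end{expl}

The proof of the Transcendence Theorem goes as follows. Assume that $\sum a_nz^n$ satisfies a differential equation, and let $L$ be its linearization. Then $f$ solves, to all orders, the recurrence associated to $L$ (Section \ref{linearization}). From $f$ we extract another solution, which continues to all of $\LL$ outside a disk (Section \ref{stirling}). The saddle point expansion of its inverse Mellin transform is a formal solution of $L$, hence again differentially algebraic. Two sums of this expansion differ by an integral along a path that spans an angle of $3\pi$. We linearize once more, and find that the integrand is single-valued (Section \ref{saddle}).

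\section{What we need about the Hardy field of $\Ranexp$}\label{hardy}

We use without mention that $\HH$ is closed under differentiation and that its elements have limits in $\RR\cup\{\pm\infty\}$. In particular, an estimate between elements of $\HH$ holds as soon as it holds at all large integers. A germ is \textbf{flat} if it is $O(x^{-N})$ for all $N$. We let $\Hpoly$ be the ring of polynomially bounded germs in $\HH$, and $\Mpoly$ its maximal ideal of flat germs. For $\Theta,R>0$ we set $$\Sigma(\Theta,R):=\{s\in\LL:\ |s|>R,\ |\arg s|<\Theta\}.$$ In expressions such as $e^{st}$ or $\re s$, a point $s\in\LL$ stands for its projection to $\CC$.

\begin{facts}[Kaiser and Speissegger \cite{KS}]\label{KSfacts}
\leavevmode
\begin{enumerate}
\item There is a multiplicative group of positive germs in $\HH$, the \textbf{principal monomials}, which contains all $x^\beta(\log x)^j$ and meets each Archimedean class at most once. Every $h\in\HH$ is the sum of a series $\sum c_{\mathfrak m}\mathfrak m$ of principal monomials with real coefficients, which converges absolutely for large $x$ and depends linearly on $h$. A nonzero $h$ is in the Archimedean class of the largest monomial of its series. The sum $h^\infty$ of the unbounded terms belongs to $\HH$, and $\exp h^\infty$ is a principal monomial.
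\item The set $\HH_{\le0}:=\{h\in\HH:\eh(h)\le0\}$ is a differential field that contains $\RR$, $\log$ and all $x^\beta$, and it is stable under composition.
\item \textup{(Continuation Theorem, for height at most $0$.)} Let $h\in\HH_{\le0}$ tend to $+\infty$. For every $\Theta$ there is an $R$ such that $h$ continues holomorphically and without zeros to $\Sigma(\Theta,R)$, and $|h(s)|\to\infty$ there as $|s|\to\infty$.
\item Let $\Rpoly$ be the set of germs all of whose monomials $\mathfrak m$ satisfy $\mathfrak m^{\pm1}\in\Hpoly$. Then $\Rpoly$ is a subfield of $\HH_{\le0}$, and $\Hpoly=\Rpoly\oplus\Mpoly$. If $h\in\Rpoly$ tends to $0$, then $e^h\in\Rpoly$.
\end{enumerate}
\end{facts}

\begin{lemma}\label{continue}
Let $p\in\HH_{\le0}$ and $d\in\NN$ be such that $p=o(x^d)$. For every $\Theta$, the germ $p$ continues holomorphically to some $\Sigma(\Theta,R)$, and $p(s)=o(|s|^d)$ there.
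\end{lemma}

\begin{proof}
If $p\ne0$, apply Fact \ref{KSfacts}(3) to $\pm x^d/p$.
\end{proof}

\begin{lemma}\label{meromorphic}
Let $p\in\HH_{\le0}$ with $p=o(x^2)$, and assume that $e^p$ extends to a meromorphic function on $\CC$. Then $e^p=\lambda^xr(x)$ for some $\lambda>0$ and $r\in\RR(x)$.
\end{lemma}

\begin{proof}
By Lemma \ref{continue} and the identity theorem, the extension agrees with $e^{p(s)}$ on some $\Sigma(2\pi,R)$. So it has finitely many zeros and poles, and it equals $re^h$ with $r$ rational, $h$ entire and $\re h=o(|s|^2)$. By the Borel--Carath\'eodory inequality $h$ is affine, and we may take $h=cs$. Then $c=\lim_{x\to+\infty} p'(x)$ is real, and hence so is $r$.
\end{proof}

\section{Differential equations give asymptotic recurrences}\label{linearization}

In this section and the next, we let $f$ and $a_n$ be as in the Transcendence Theorem, and we assume that $F:=\sum a_nz^n$ is differentially algebraic over $\CC(\{z\})$.

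Set $\delta:=z\,d/dz$. For a polynomial $P$ in $Y_0,\dots,Y_m$, we write $P[F]:=P(F,\delta F,\dots,\delta^mF)$ and $P_j:=\partial P/\partial Y_j$. Choose a nonzero $P$ with coefficients in $\CC\{z\}$ such that $P[F]=0$, with $m$ minimal and then of minimal total degree. Thus $P_m[F]\ne0$. The linearization of $P$ at $F$ is
\begin{equation}\label{L}
L:=\sum_{j=0}^mP_j[F]\,\delta^j=\sum_{k\ge0}z^kL_k(\delta).
\end{equation}
Here the $L_k$ are complex polynomials of degree at most $m$, and at least one of them has degree $m$.

\begin{df}
For positive $h\in\HH$ and $K\in\NN$, set $$E_K(h):=\sum_{k<K}L_k(x-k)\frac{h(x-k)}{h(x)}.$$ We say that $h$ \textbf{solves $L$} if, for every $N$, we have $E_K(h)=O(x^{-N})$ for all sufficiently large $K$.
\end{df}

\begin{lemma}\label{bender}
For every $K\ge1$, we have $$\sum_{k<K}L_k(n-k)a_{n-k}=O\big(n^mf(n-K)\big).$$
\end{lemma}

\begin{proof}
Put $p:=\log f$. Then $p'\to+\infty$, and hence $p''>x^{-3/2}$ for large $x$. Choose a positive, logarithmically convex sequence $(M_n)_{n\ge0}$ with $M_n=f(n)$ for large $n$. Convexity gives $M_iM_j\le M_0M_{i+j}$, as well as $$M_jM_{n-j}\le M_{n-K}\frac{M_j^2}{M_{2j-K}}\quad\text{for }K\le j\le n/2.$$ For large $j$ and $l:=\lfloor j/2\rfloor$, the bound on $p''$ gives $$M_KM_{2j-K}\ge M_{j-l}M_{j+l}\ge M_j^2e^{c\sqrt j}$$ with some $c>0$. Therefore, for every fixed $A$,
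\begin{equation}\label{convolution}
\sum_{K\le j\le n/2}j^AM_jM_{n-j}=O(M_{n-K}).
\end{equation}

Now consider a term $C(z)Y_{j_1}\cdots Y_{j_d}$ of $P$, with $C=\sum C_nz^n$. Its contribution to the coefficient of $z^n$ in $P[F]$ is $$\sum_{n_0+\dots+n_d=n}C_{n_0}\prod_{i=1}^dn_i^{j_i}a_{n_i}.$$ For large $n$, at most one index exceeds $n-K$. The tuples with $n_i>n-K$ for some $i\ge1$, taken over all terms of $P$, contribute exactly $\sum_{k<K}L_k(n-k)a_{n-k}$. The contribution of those with $n_0>n-K$ grows at most exponentially, so it is $O(M_{n-K})$.

In any other tuple, let $n-l$ be the largest index, and put $j:=\min\{l,n-l\}$. For large $n$ we have $K\le j\le n/2$ and $l\le dj$. So there are $O(j^d)$ tuples with a given $j$. As $C_n$ and $a_n$ are $O(M_n)$, each of them contributes $O(n^mj^{md}M_jM_{n-j})$. The lemma now follows from \eqref{convolution} and $P[F]=0$.
\end{proof}

\begin{prop}\label{slope}
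The germ $f$ solves $L$, and there are a rational $\alpha>0$, a real $b$ and an $\epsilon\in(0,1)$ such that $$f'/f=\alpha\log x+b+O(x^{-\epsilon}).$$
\end{prop}

\begin{proof}
Let $k_0$ be least with $L_{k_0}\ne0$. Lemma \ref{bender} with $K=k_0+1$ gives $f(n)/f(n-1)=O(n^m)$. We may therefore replace $a_{n-k}$ by $f(n-k)$ in that lemma. Moreover, with $p:=\log f$, the limit $\alpha:=\lim p'/\log x$ is finite and nonnegative, and $p''=O(1/x)$ by l'H\^opital's rule. Put $u:=e^{-p'}$. Then $u\to0$, $u=x^{-\alpha+o(1)}$ and $f(x-k)/f(x)=u^k(1+O(1/x))$, so that
\begin{equation}\label{rec}
E_K(f)=\sum_{k<K}L_k(x-k)\,u^k\big(1+O(1/x)\big)=O(x^mu^K).
\end{equation}

Suppose that $\alpha=0$. Let $k_1$ be least with $\deg L_{k_1}=m$, and take $K=k_1+1$. The last term of the sum has the exact order $x^mu^{k_1}=x^{m+o(1)}$, the others are $O(x^{m-1})$, and the right-hand side is $o(x^mu^{k_1})$. This is impossible. So $\alpha>0$, and $f$ solves $L$ by \eqref{rec}.

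Next, set
\begin{equation}\label{B}
\mu:=\max_k(\deg L_k-\alpha k)\quad\text{and}\quad B(T):=\sum b_kT^k,
\end{equation}
where the sum is over the finitely many $k$ attaining the maximum, and $b_k$ is the leading coefficient of $L_k$. Put $U:=x^\alpha u=x^{o(1)}$. Dividing \eqref{rec} by $x^\mu$, with $K$ large, we find $B(U)=O(x^{-c})$ for some $c>0$. If $B$ were a monomial, or if $U$ tended to $0$ or $+\infty$, we would have $|B(U)|=x^{o(1)}$. So the maximum in \eqref{B} is attained at least twice, which makes $\alpha$ rational, and $U$ tends to a positive root $e^{-b}$ of $B$. It follows that $U-e^{-b}=O(x^{-\epsilon})$ for some $\epsilon\in(0,1)$, as required.
\end{proof}

\section{The recurrence has a solution of Stirling type}\label{stirling}

\begin{df}\label{stirling_df}
A germ is \textbf{of Stirling type} if it has the form $e^p$ with $$p=\alpha(x\log x-x)+bx+\ell,\qquad \ell'\in x^{-1/q}\RR\{x^{-1/q}\},$$ where $q$ and $q\alpha$ are positive integers and $b\in\RR$.
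\end{df}

The point of this definition is that $\ell'$ \emph{converges}. To find such a solution of $L$, we compute modulo flat germs. The field $\Hpoly[i]/\Mpoly[i]$ carries the real-valued valuation $$\nu(h):=-\lim_{x\to+\infty}\frac{\log|h(x)|}{\log x},$$ and we let $\K$ be its completion. Flat germs in $\HH$ have flat derivatives, and $h'/h=O(1/x)$ for every $h\in\Hpoly\setminus\Mpoly$. So $\partial:=d/dx$ induces a derivation of $\K$ with $\nu(y')\ge\nu(y)+1$. Its constants are the complex numbers, because $h'=O(x^{-N})$ with $N>1$ implies that $h$ is within $O(x^{1-N})$ of a constant.

Given a nonzero $y\in\K$, we can choose $y_0\in\Hpoly[i]$ with $\nu(y/y_0-1)>0$ whose real and imaginary parts are zero or not flat. Then $y_0$ eventually stays in one closed quadrant, so
\begin{equation}\label{logder}
\nu\Big(\frac{y'}y-\frac{y_0'}{y_0}\Big)>1,\qquad \frac{y_0'}{y_0}=O\Big(\frac1x\Big),\qquad \int^x\im\frac{y_0'}{y_0}=O(1).
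\end{equation}

For a positive integer $q$, the field $\K$ contains $$\F:=\CC((x^{-1/q}))\quad\text{and}\quad\E:=\bigoplus_{0\le\beta<1/q}x^\beta\F[\log x].$$

\begin{lemma}\label{firstorder}
If $a\in\F$, $y\in\K$ and $y'-ay\in\E$, then $y\in\E$.
\end{lemma}

\begin{proof}
If $\nu(a)<1$, then $\partial-a$ is bijective on $\K$ with inverse $-\sum_{n\ge0}(a^{-1}\partial)^na^{-1}$, and this inverse preserves $\E$.

If $\nu(a)\ge1$, then $a=\gamma/x+w'/w$ with $\gamma\in\CC$ and $w\in\F\setminus\{0\}$. Dividing $y$ by $w$, we may assume that $a=\gamma/x$. Now $\partial-\gamma/x$ maps $\E$ onto $\E$: one solves term by term, raising the degree in $\log x$ by at most one. So we may assume that $y'=\gamma y/x$ and $y\neq0$. By \eqref{logder}, $\gamma$ is real. Hence $x^{-\gamma}y$ is a constant of $\K$, and $y\in\E$.
\end{proof}

\begin{prop}\label{extract}
Some germ of Stirling type solves $L$.
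\end{prop}

\begin{proof}
Let $\alpha$, $b$, $\epsilon$, $\mu$ and $B$ be as in Proposition \ref{slope} and \eqref{B}, and choose $q$ with $q\alpha\in\NN$. Write $f=f_1g$, where $f_1:=\exp(\alpha(x\log x-x)+bx)$; thus $g'/g=O(x^{-\epsilon})$. We proceed in three steps.

\medskip\noindent\textbf{Step 1: a differential equation for $g$.}
On the one-dimensional $\K$-vector space $g\K$, set $\nu(gy):=\nu(y)$ and $\partial(gy):=g\cdot(y'+yg'/g)$. Then $\partial$ raises $\nu$ by at least $\epsilon$. So $g\K$ is a module over the ring $\W$ of all formal operators $\sum_{j,l\ge0}c_{jl}x^{-j/q}\partial^l$ with $c_{jl}\in\CC$. By Taylor's formula, $g(x-k)=e^{-k\partial}g$ in $g\K$. Since $f_1(x-k)/f_1(x)$ is $e^{-bk}x^{-\alpha k}$ times a power series in $1/x$ with constant term $1$, the operator $$T:=x^{-\mu}\sum_{k\ge0}L_k(x-k)\frac{f_1(x-k)}{f_1(x)}\,e^{-k\partial}$$ belongs to $\W$ and is congruent to $B(e^{-b-\partial})$ modulo $x^{-1/q}$. The statement that $f_1g$ solves $L$ is equivalent to $Tg=0$.

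Let $d$ be the order of the nonzero power series $B(e^{-b-\partial})$ in $\partial$, and give $x^{-j/q}\partial^l$ the weight $(d+1)j+l$. Then $T$ is a nonzero multiple of $\partial^d$ plus terms of larger weight. Also, commuting $\partial$ with a power of $x$ produces only extra terms of larger weight. So every monomial with $l\ge d$ is congruent, modulo $\W T$, to a sum of terms of larger weight. Repeating this reduction and passing to the limit, we get an operator $$D=\partial^d+\sum_{l<d}c_l\partial^l\in\W T,\qquad c_l\in\F,$$ and $Dg=0$. After replacing $q$ by a multiple, the formal theory of linear differential equations \cite[Chapter 3]{PS} provides a factorization $D=(\partial-\alpha_d)\cdots(\partial-\alpha_1)$ with all $\alpha_j\in\F$.

\medskip\noindent\textbf{Step 2: the expansion of $g$.}
One of the factors $\partial-\alpha_j$ annihilates a nonzero element $gy$ of $g\K$, so that $g'/g=\alpha_j-y'/y$. Using \eqref{logder}, taking real parts and integrating, we obtain $\log g=Q+O(\log x)$ with $Q\in\RR[x^{1/q}]$. Since $g'/g\to0$, we have $Q=o(x)$. Thus $h:=ge^{-Q}$ lies in $\Hpoly\setminus\Mpoly$, and its image in $\K$ is annihilated by the product of the operators $\partial+Q'-\alpha_j$. By Lemma \ref{firstorder}, this image is a nonzero finite sum
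\begin{equation}\label{expansion}
\sum_{\beta,j}x^\beta(\log x)^jG_{\beta,j},\qquad 0\le\beta<1/q,\quad G_{\beta,j}\in\F.
\end{equation}

For every $N$, the germ $h$ is within $O(x^{-N})$ of a finite truncation of \eqref{expansion}. By Fact \ref{KSfacts}(1), the coefficient of any $x^\gamma(\log x)^j$ in \eqref{expansion} is therefore its coefficient in the series of principal monomials of $h$. That series is real and converges absolutely, so every $G_{\beta,j}$ is real and convergent.

\medskip\noindent\textbf{Step 3: removing the logarithms.}
Fix a $\beta$ that occurs in \eqref{expansion}, and let $j$ be largest with $G:=G_{\beta,j}\ne0$. The operators in $\W$ preserve each summand $e^Qx^\gamma\F[\log x]$ of $e^Q\E$. On polynomials of degree at most $j$ in $\log x$, they commute with taking the coefficient of $(\log x)^j$. Hence $T(e^Qx^\beta G)=0$, which means that $f_1e^Qx^\beta|G|$ solves $L$. This germ is of Stirling type.
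\end{proof}

\section{Saddle series are differentially transcendental}\label{saddle}

In this section, we fix an arbitrary germ $f_*=e^p$ of Stirling type, with the notation of Definition \ref{stirling_df} and $q\ge3$. We also fix $R>0$ such that the series $\ell'$ converges absolutely for $|s|\ge R/2$. Then $p$ is holomorphic on all of $\{s\in\LL:|s|>R/2\}$.

Let $\gamma(\theta_1,\theta_2)$ be the path in $\LL$ that comes from $\infty$ along $\arg s=\theta_1$, follows the circle $|s|=R$ up to the argument $\theta_2$, and leaves along $\arg s=\theta_2$. For $j\in\ZZ$, set $$\psi_j(t):=(-1)^j\int_{\gamma((2j-1)\pi,(2j+1)\pi)}f_*(s)e^{st}\,ds.$$ On both rays we have $\log|f_*(s)|\sim-\alpha|s|\log|s|$, so $\psi_j$ is entire.

We use the saddle point $v\in\LL$ of the integrand as our variable, and set $$t=-p'(v),\qquad z=e^t,\qquad\eta=v^{-1/q},\qquad\kappa:=1/(q\alpha).$$ Then $e^{\kappa t}$ is $\eta$ times a unit of $\CC\{\eta\}$. Therefore $z\in\eta\CC\{\eta\}$, and $\delta=d/dt$ is $\eta\,d/d\eta$ times a unit of $\CC\{\eta\}$. The integrand becomes $e^{S(s,v)}$, where $$S(s,v):=\alpha s\big(\log(s/v)-1\big)+\ell(s)-s\ell'(v).$$ Finally, for a large $v_0$, we set $$\Lambda:=v^{1/2}e^{S(v,v)},\qquad H_j:=\psi_j/\Lambda,$$ $$V_j:=\{v\in\LL:\ |v|>v_0,\ |\arg v-2\pi j|<5\pi/4\}.$$ Note that $\log\Lambda=-\alpha v+o(|v|)$ on each $V_j$, and that $\delta\Lambda/\Lambda\in\CC(\{\eta\})$.

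\begin{lemma}\label{estimates}
\leavevmode
\begin{enumerate}
\item For large real $v$, we have $$\psi_0=\int_{v+i\RR}f_*(s)e^{st}\,ds\quad\text{and}\quad\int_{v+i\RR}|f_*(s)e^{st}|\,|ds|=O(\Lambda),$$ and $H_0\to i\sqrt{2\pi/\alpha}$ as $v\to+\infty$.
\item Each $H_j$ is bounded on $V_j$.
\item On $V_j\cap V_{j+1}$, we have $H_j-H_{j+1}=O(e^{-c|v|})$ for some $c>0$. On $V_0\cap V_1$, we have $$\psi_0-\psi_1=\int_\Gamma f_*(s)e^{st}\,ds,\quad\text{where }\Gamma:=\gamma(-\pi/2,5\pi/2).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Rotating $s$ and $v$ by $2\pi j$ only replaces $\ell$ by another of its determinations. We shall not use that $\ell$ is real, so it suffices to treat $j=0$. Below, $c$ and $C$ denote positive constants.

For bounded arguments and $|s|\ge R$, we have
\begin{multline}\label{modulus}
\re S(s,v)=\alpha\re s\,\log\frac{|s|}{e|v|}-\alpha\im s\,(\arg s-\arg v)\\+O\big(|s|^{1-1/q}+|s||v|^{-1/q}\big).
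\end{multline}
Put $\Phi(\tau):=\tau\log\tau-\tau+1$ and $\omega(\tau):=\min\{|\tau-1|,|\tau-1|^2\}$. Then
\begin{equation}\label{phase}
S(v\tau,v)-S(v,v)=\alpha v\,\Phi(\tau)+O\big(|v|^{1-1/q}\omega(\tau)\big)
\end{equation}
for $|\arg\tau|\le\pi/2$ and $|v\tau|\ge R$. Indeed, the error term equals $\ell(v\tau)-\ell(v)-v(\tau-1)\ell'(v)$. For $|\tau-1|\le1/2$ we bound it using $\ell''=O(|s|^{-1-1/q})$, and otherwise using $\ell=O(|s|^{1-1/q})$ and $\ell'=O(|s|^{-1/q})$.

(1) Let $v$ be large and real. By \eqref{modulus}, the integrand decays exponentially as $s\to\infty$ with $\re s\le v$ and $|\arg s|\le\pi$. So the path can be moved to $v+i\RR$. For $\tau=1+iy$ we have $$\re\Phi(\tau)=-\int_0^{|y|}\arctan y'\,dy'\le-c\,\omega(\tau).$$ Substitute $s=v+iy\sqrt v$. By \eqref{phase}, the function $e^{S(s,v)-S(v,v)}$ is bounded by $e^{-c\min\{|y|,y^2\}}$ and tends to $e^{-\alpha y^2/2}$. So (1) follows by dominated convergence.

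(2) Let first $|\arg v-\pi|\le\pi/4$. By \eqref{modulus}, the integrand decays exponentially in each of the sectors
\begin{equation}\label{sectors}
-\pi\le\arg s\le-\frac\pi2,\qquad|\arg s-\pi|\le\frac\pi4,\qquad\frac{5\pi}2\le\arg s\le3\pi.
\end{equation}
So $\psi_0$ is the integral along $\gamma(-\pi/2,\arg v)$. By \eqref{modulus} again, the incoming ray and the arc contribute $O(|v|^{\alpha R})$, whereas $|\Lambda|\ge e^{c|v|}$. On the outgoing ray, $s=v\tau$ with $\tau>0$. There $\Phi(\tau)\ge c\,\omega(\tau)$, and $\re v\le-|v|/\sqrt2$. By \eqref{phase}, this ray contributes at most $$|\Lambda|\,|v|^{1/2}\int_0^\infty e^{-c|v|\omega(\tau)}\,d\tau=O(|\Lambda|).$$ Thus $H_0$ is bounded for $|\arg v-\pi|\le\pi/4$ and, symmetrically, for $|\arg v+\pi|\le\pi/4$. By (1), it is bounded for $\arg v=0$. Estimating along the original path gives $|\psi_0|\le e^{C|v|}$, and hence $|H_0|\le e^{C|v|}$, on $V_0$. The two remaining sectors have opening $3\pi/4<\pi$, so (2) follows from the Phragm\'en--Lindel\"of principle.

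(3) In $\psi_0-\psi_1$, the two integrals along $\arg s=\pi$ cancel, which leaves the integral along $\gamma(-\pi,3\pi)$. On $V_0\cap V_1$, the decay in the sectors \eqref{sectors} allows us to replace this path by $\Gamma$. By \eqref{modulus}, the result is $O(|v|^{\alpha R})$, and it remains to divide by $\Lambda$.
\end{proof}

We now use the following classical results; see \cite[Chapter XI]{HS}.

\begin{facts}\label{gevrey}
\leavevmode
\begin{enumerate}
\item \textup{(Ramis--Sibuya.)} Let finitely many open sectors cover a punctured disk about $\eta=0$. Suppose given a bounded holomorphic function on each, such that the differences on the overlaps are $O(\exp(-c|\eta|^{-q}))$ for some $c>0$. Then these functions have a common asymptotic expansion in $\CC[[\eta]]$, of Gevrey order $1/q$.
\item The holomorphic functions on a sector that have an expansion of Gevrey order $1/q$ form a differential algebra over $\CC\{\eta\}$, and taking expansions is a homomorphism. If the opening of the sector exceeds $\pi/q$, this homomorphism is injective \textup{(Watson's lemma)}.
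\end{enumerate}
\end{facts}

A rotation by $2\pi q$ changes $\ell$ by an additive constant and multiplies $v^{1/2}$ by $(-1)^q$. Hence $H_{j+q}(ve^{2\pi iq})=H_j(v)$. So, as functions of $\eta$, the functions $H_0,\dots,H_{q-1}$ satisfy the hypotheses of Fact \ref{gevrey}(1). We call their common expansion $$\widehat H\in\CC[[\eta]]$$ the \textbf{saddle series} of $f_*$.

\begin{prop}\label{transcendental}
The saddle series is not differentially algebraic over $\CC(\{\eta\})$.
\end{prop}

\begin{proof}
Suppose that it is. Choose a nonzero polynomial $A$ over $\CC\{\eta\}$, of minimal total degree, with $A[\widehat H]=0$. Then $A_k[\widehat H]\ne0$ for some partial derivative $A_k$. In the variable $\eta$, the sectors $V_j$ have opening $5\pi/(2q)$, so $A[H_0]=A[H_1]=0$ by Fact \ref{gevrey}(2). On $V_0\cap V_1$ we therefore have $$\sum_kB_k\,\delta^k(H_0-H_1)=0,\qquad B_k:=\int_0^1A_k[\rho H_0+(1-\rho)H_1]\,d\rho,$$ and $B_k$ has the expansion $A_k[\widehat H]$. Since $\delta\Lambda/\Lambda\in\CC(\{\eta\})$, it follows that $\psi_0-\psi_1$ satisfies a linear differential equation whose coefficients have expansions in $\CC((\eta))$. These expansions are not all zero, as one sees from the largest $k$ with $A_k[\widehat H]\ne0$.

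We restrict this equation to $t=-i\alpha\pi-y$ with $y\to+\infty$. There $\arg v\to\pi$, and $\eta$ is a convergent power series of order one in $e^{-\kappa y}$. By Lemma \ref{estimates}(3), $\psi_0-\psi_1$ is given by $$X(y):=\int_\Gamma\varphi(s)e^{-sy}\,ds,\qquad\varphi(s):=f_*(s)e^{-i\alpha\pi s}.$$ On both rays of $\Gamma$ we have $\log|\varphi(s)|\sim-3\pi\alpha|s|/2$, and $\re s\ge-R$ on all of $\Gamma$. So $X$ is defined for $y\ge0$, and it is $O(e^{Ry})$, as is each of its derivatives. After multiplying the differential equation by a power of $e^{\kappa y}$, we obtain polynomials $r_0\ne0,r_1,r_2,\dots$ such that
\begin{equation}\label{Xequation}
\sum_{k<K}e^{-k\kappa y}\,r_k(d/dy)X=O\big(e^{(R-K\kappa)y}\big)\quad\text{for every }K.
\end{equation}

For $\re\sigma<-R$, set
\begin{equation}\label{cauchy}
\widetilde X(\sigma):=\int_0^\infty X(y)e^{\sigma y}\,dy=\int_\Gamma\frac{\varphi(s)}{s-\sigma}\,ds.
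\end{equation}
By \eqref{Xequation} and integration by parts, the function $$\sum_{k<K}r_k(k\kappa-\sigma)\,\widetilde X(\sigma-k\kappa)$$ extends holomorphically to $\re\sigma<K\kappa-R$. Solving for the term with $k=0$, we can continue $\widetilde X$ to the right in steps of length $\kappa$. As $K$ is arbitrary, $\widetilde X$ extends meromorphically to $\CC$.

On the other hand, the last integral in \eqref{cauchy} defines a holomorphic function $Z$ on the disk $|\sigma|<R$. Exactly one point of $\Gamma$ lies over $-R$, namely the one with argument $\pi$. By Cauchy's formula, the continuation of $\widetilde X$ into the disk near $-R$ is therefore $Z-2\pi i\varphi$, with the determination of $\varphi$ near $\arg s=\pi$. So this determination extends meromorphically to the disk. By the identity theorem, $\varphi$ is single-valued on $R/2<|s|<R$, and hence so is $p'=\varphi'/\varphi+i\alpha\pi$. But $p'(se^{2\pi iq})=p'(s)+2\pi iq\alpha$, a contradiction.
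\end{proof}

\begin{proof}[Proof of the Transcendence Theorem]
Suppose that $F=\sum a_nz^n$ is differentially algebraic over $\CC(\{z\})$, and let $L$ be as in \eqref{L}. By Proposition \ref{extract}, we may take $f_*$ to be a solution of $L$.

Let $v$ be large and real. As in Lemma \ref{estimates}(1), we have $$z^kL_k(\delta)\psi_0=\int_{v+i\RR}L_k(s)f_*(s)e^{(s+k)t}\,ds.$$ Since $f_*$ decays exponentially in vertical strips, we can move the line to $v-k+i\RR$. Replacing $s$ by $s-k$ and summing over $k$ gives $$\sum_{k<K}z^kL_k(\delta)\psi_0=\int_{v+i\RR}E_K(f_*)(s)\,f_*(s)e^{st}\,ds.$$ Now $E_K(f_*)$ is a convergent Laurent series in $s^{-1/q}$. Given $N$, it is therefore $O(|s|^{-N})$ in the complex domain for all large $K$. By Lemma \ref{estimates}(1), the right-hand side is then $O(v^{-N}\Lambda)$. We divide by $\Lambda$, take expansions and let $K\to\infty$. Since the degrees of the $L_k$ are bounded and $z\in\eta\CC\{\eta\}$, we get $$(\Lambda^{-1}L\Lambda)\,\widehat H=0\quad\text{in }\CC((\eta)).$$

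The operator $\Lambda^{-1}L\Lambda$ is nonzero. Its coefficients lie in the differential field generated over $\CC(\{\eta\})$ by $F(z(\eta))$, and this field has finite transcendence degree over $\CC(\{\eta\})$. Hence $\widehat H$ is differentially algebraic over $\CC(\{\eta\})$, which contradicts Proposition \ref{transcendental}.
\end{proof}

\section{Series with finite radius of convergence}\label{radius_section}

Here the continuation of $f$ on $\LL$ yields too many branches of $G_f$ for a single differential equation.

\begin{proof}[Proof of the Finite Radius Theorem]
If $f=\lambda^xr(x)$, then $G_f$ is D-finite. Conversely, assume that $G_f$ is differentially algebraic. After rescaling $z$, we may assume that $\log f=o(x)$. By Lemma \ref{continue}, there is an integer $R$ such that $f$ continues to $\Sigma(4\pi,R/2)$, with $\log f(s)=o(|s|)$. By Lemma \ref{meromorphic}, it suffices to extend $f$ meromorphically to $\CC$.

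For $\re t>0$, set $$Y(t):=\sum_{n\ge R}f(n)e^{-nt}\quad\text{and}\quad\phi(t):=\int_R^\infty f(s)e^{-st}\,ds.$$ For $|\theta|<4\pi$, we may instead integrate along the circle from $R$ to $Re^{i\theta}$ and then along the ray $\arg s=\theta$. This integral converges for $|\arg t+\theta|<\pi/2$, so $\phi$ continues to $\{t\in\LL:|\arg t|<4\pi\}$. The Abel--Plana formula gives, for $t>0$, $$Y(t)-\phi(t)=e^{-Rt}\left(\frac{f(R)}2+i\int_0^\infty\frac{f(R+iy)e^{-iyt}-f(R-iy)e^{iyt}}{e^{2\pi y}-1}\,dy\right),$$ and the right-hand side is holomorphic for $|\im t|<2\pi$. So a small loop about $0$ turns $Y$ into $Y+w$, where $$w(t):=\phi(te^{2\pi i})-\phi(t)$$ is holomorphic for $|\arg t|<2\pi$. Put $w_n(t):=w(t-2\pi in)$. Since $Y$ is $2\pi i$-periodic, a small loop about $2\pi in$ adds $w_n$ to $Y$. It leaves $w_{n'}$ unchanged for $n'\ne n$.

By assumption, $P(Y,Y',\dots,Y^{(m)})=0$ for some polynomial $P$ over $\CC[e^{-t}]$, of total degree $d\ge1$, say. By analytic continuation, $Y+\sum_{n\in I}w_n$ satisfies the same equation on $\re t>0$, for every finite $I\subseteq\ZZ$. Let $\widetilde P$ be the symmetric $d$-linear form associated to the part of $P$ of degree $d$, and put $W_n:=(w_n,w_n',\dots,w_n^{(m)})$. Taking the alternating sum over all $I\subseteq\{n_1,\dots,n_d\}$, we get $$\widetilde P(W_{n_1},\dots,W_{n_d})=0\quad\text{for distinct }n_1,\dots,n_d.$$ Suppose that $w_0,\dots,w_m$ are linearly independent over $\CC$. Then, by the Wronskian criterion, any $m+1$ consecutive $W_n$ form a basis over the field of meromorphic functions on $\re t>0$. Letting $n_1,\dots,n_d$ range over $d$ disjoint such blocks gives $\widetilde P=0$, which is false. So there is a nontrivial relation
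\begin{equation}\label{relation}
c_0w_0+\dots+c_mw_m=0,\qquad c_n\in\CC.
\end{equation}
Near a point $2\pi in$ with $c_n\ne0$, all terms other than the $n$th are holomorphic. Hence $w$ extends holomorphically to a disk about $0$.

Put $g(s):=f(se^{-2\pi i})-f(s)$. Then $$w(t)=\int_R^{Re^{-2\pi i}}f(s)e^{-st}\,ds+e^{-Rt}J(t),\qquad J(t):=\int_0^\infty g(R+s)e^{-st}\,ds.$$ The integral along the circle is entire, so $J$ is holomorphic near $0$. In the definition of $J$, the ray can be rotated through any angle of absolute value at most $3\pi/4$. Thus $J$ continues to $|\arg t|<5\pi/4$, and $J=O(1/|t|)$ as $t\to\infty$ with $|\arg t|\le\pi$. Being single-valued near $0$, the function $J$ is entire, so $J=0$ by Liouville's theorem. Therefore $g=0$, that is, $f$ is single-valued.

Relation \eqref{relation} now reads $$\oint_{|s|=R}f(s)C(s)e^{-st}\,ds=0\quad\text{for all }t,\qquad C(s):=\sum_{n=0}^mc_ne^{2\pi ins}.$$ Expanding in powers of $t$, we see that the Laurent series of $fC$ has no terms of negative degree. So $fC$ is entire and, as $C\ne0$, the function $f$ is meromorphic on $\CC$.
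\end{proof}

\section{Definable solutions of linear recurrences}\label{recurrence_section}

\begin{lemma}\label{ratio}
Let $p\in\Rpoly$ and $k\in\NN$ be such that $h:=p(x+k)-p(x)$ is $O(\log x)$. Then $e^h\in\Rpoly$.
\end{lemma}

\begin{proof}
By Wilkie \cite[Theorem 1.11]{Wi}, a germ in $\HH$ lies in $\Rpoly$ exactly when it has a definable holomorphic continuation to a right translate of a sector of opening greater than $\pi$ about the positive real axis. This condition is invariant under translation, so $h\in\Rpoly$. Write $h=h^\infty+c+h^0$, with $h^\infty$ as in Fact \ref{KSfacts}(1), $c\in\RR$ and $h^0\in\Rpoly$ tending to $0$. The principal monomial $\exp h^\infty$ and its reciprocal are polynomially bounded, so the lemma follows from Fact \ref{KSfacts}(4).
\end{proof}

\begin{proof}[Proof of the Recurrence Theorem]
Sums of D-finite series are D-finite, which gives one direction. Conversely, let $G_f$ be D-finite and $f\ne0$, say $f>0$. Then there are real polynomials $A_0,\dots,A_d$ with $A_0A_d\ne0$ such that
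\begin{equation}\label{linear}
\sum_{k=0}^dA_k(x)f(x+k)=0
\end{equation}
at all large integers, and hence in $\HH$. The ratio $f(x+1)/f(x)$ and its reciprocal are polynomially bounded, since otherwise the last or the first term of \eqref{linear} would dominate all others. In particular, $\log f=O(x\log x)$. By Fact \ref{KSfacts}(4), there is a $p\in\Rpoly$ such that $\log f-p$ is flat. Put $f_0:=e^p$.

The germ $\sum_kA_k(x)f_0(x+k)/f_0(x)$ is flat by \eqref{linear}, and it lies in $\Rpoly$ by Lemma \ref{ratio}. So it is zero, and $f_0$ satisfies \eqref{linear}. By Lemma \ref{continue}, $f_0$ is holomorphic on a right half-plane, and \eqref{linear} continues it meromorphically to $\CC$. Lemma \ref{meromorphic} now gives $f_0=\lambda^xr(x)$.

Finally, $f-f_0=o(f)$ is again a solution of \eqref{linear}, so we can repeat the argument unless it is zero. The solutions obtained in this way lie in distinct Archimedean classes, hence are linearly independent. A solution in $\HH$ is determined by its values at large integers, so there are at most $d$ of them, and the process stops.
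\end{proof}

\end{document}
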